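# THE INNER EDGE OF RECTANGULAR RANDOM BLOCKS: UNIVERSALITY THROUGHOUT THE BESSEL–AIRY CROSSOVER

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the smallest positive eigenvalues of a chiral Hermitian matrix whose $M\times N$ block has independent real or complex entries. Feinberg and Zee observed, for Gaussian blocks, that the Airy behavior at the inner edge of the spectrum gives way to Bessel behavior as $M/N\to1$. For non-Gaussian blocks, universality has been known when $M/N$ stays away from $1$ and when $M-N$ is very small. We close the gap between these regimes. If $M/N$ and the fourth moments are bounded, the inner edge has Airy statistics, and the smallest singular value has Tracy–Widom fluctuations, whenever $M-N\to\infty$ at any rate. If $M-N$ is fixed, we obtain Bessel statistics for identically distributed entries assuming only finite variance. We use two methods. Large $M-N$ is treated by a resolvent comparison, in which the third moment is removed by reversing the sign of a column. Small $M-N$ is treated by a decimation that shrinks the block and preserves $M-N$.

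## 1 Introduction

Hermitian matrices of the form

$$H=\begin{pmatrix}0&C^*\\ C&0\end{pmatrix},\qquad C=N^{-1/2}X, \tag{1.1}$$

with $X$ a random $M\times N$ block, serve as models of Dirac operators and of scattering between two families of states. We write

$$r=M/N,\qquad \nu=M-N,$$

and assume $1\le r\le r_0$ for some fixed $r_0$. The index $i$ labels rows of $X$ and $\alpha$ labels columns. If $\sigma_1\le\dots\le\sigma_N$ are the singular values of $X$, the spectrum of $H$ consists of $\nu$ zeros and the pairs $\pm\lambda_j$, where $\lambda_j=\sigma_j/\sqrt N$.

Throughout, the entries $X_{i\alpha}$ are independent, and are either real ($\beta=1$) or complex ($\beta=2$). They are *standard*, meaning that $\mathbb EX_{i\alpha}=0$, $\mathbb E|X_{i\alpha}|^2=1$, and also $\mathbb EX_{i\alpha}^2=0$ if $\beta=2$. Their laws may depend on $i,\alpha$ and $N$. The Gaussian block is denoted by $\Gamma_{M,N}$.

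Feinberg and Zee [1] derived the limiting density for this class of blocks by a large $N$ renormalization argument. It is the Marchenko–Pastur law [2], supported on two lobes $b\le|\lambda|\le a$, where in our normalization

$$a=\sqrt r+1,\qquad b=\sqrt r-1.$$

For complex Gaussian blocks they also found Airy behavior near $b$, and read its breakdown at $r\to1$ as the onset of Bessel behavior.

The Gaussian crossover is now understood. Put

$$w=\tfrac12\big(N^{-1/2}-M^{-1/2}\big)^{1/3}\asymp \nu^{1/3}N^{-1/2}. \tag{1.2}$$

For $X=\Gamma_{M,N}$ and each fixed $k$, as $N\to\infty$,

$$\Big(\frac{\sigma_j-(\sqrt M-\sqrt N)}{w}\Big)_{j\le k}\Longrightarrow(\mathfrak a_j)_{j\le k}\qquad\text{if }\nu\to\infty, \tag{1.3}$$

$$\big(N\sigma_j^2\big)_{j\le k}\Longrightarrow(\mathfrak b_j)_{j\le k}\qquad\text{if $\nu$ is fixed}. \tag{1.4}$$

Here $\mathfrak a_1<\mathfrak a_2<\cdots$ are the eigenvalues of the stochastic Airy operator, so that $-\mathfrak a_1$ has the Tracy–Widom law $TW_\beta$. The $\mathfrak b_j$ are the ordered points of the Bessel process with parameters $\beta,\nu$. For (1.4) see [3]. The limit (1.3) at arbitrary rates is due to Li, Valkó and Xu [4, Theorems 1 and B], following [5, 6]. They state it for the point process of the $\sigma_j^2$; the passage to the form (1.3) is given in the Appendix.

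For other entries, the known results lie at the two ends of the crossover. With $r$ bounded away from $1$, Feldheim and Sodin [7] proved (1.3) for symmetric subgaussian entries, and Pillai and Yin [8] for subexponential entries. Bao, Lee and Xu [9] treated a class of symmetric heavy-tailed laws in the same regime. At the other end, Tao and Vu [10] proved universality for square and very nearly square blocks, assuming a large finite number of moments ($10^4$ suffices). Wang [11] obtained quantitative comparisons for subexponential entries and $\nu=N^{o(1)}$. Sparse and Lévy square matrices are treated in [12]. To our knowledge, (1.3) was open for $\nu=\lfloor\sqrt N\rfloor$, say, even for the random signs used in [1], and (1.4) was open for general entries of finite variance.

We prove the following.

**Theorem A.** *If $\sup\mathbb E|X_{i\alpha}|^4<\infty$ and $\nu\to\infty$, at any rate, then (1.3) holds.*

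**Theorem B.** *If $\nu$ is fixed and the variables $|X_{i\alpha}|^2$ are uniformly integrable, then (1.4) holds. In particular, it holds for independent copies of any one standard variable.*

**Theorem C.** *Let $0<\epsilon\le1$. If $\sup\mathbb E|X_{i\alpha}|^{2+\epsilon}<\infty$, $\nu\to\infty$ and $\nu\le N^{10^{-6}\epsilon^3}$, then (1.3) holds.*

Every sequence $\nu(N)$ has a constant or a divergent subsequence. Theorems A and B therefore determine all limits of the inner edge under a fourth moment bound. Airy behavior survives $r\to1$, and is lost only when $r-1$ is of order $1/N$.

We do not claim that four moments are necessary in Theorem A. Some condition beyond the variance is needed: by [9], for fixed $r>1$ the limit (1.3) fails for certain laws with tail index below $10/3$.

In Section 2 we prove a local law that is uniform in $r$. In Section 3 we use it to obtain (1.3) when $\nu$ exceeds an arbitrarily small power of $N$. Section 4 develops the decimation, and Section 5 assembles the theorems.

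The positive constants $K,c$ may change from line to line. They depend only on fixed parameters, such as $r_0$, $k$ and the moment bounds, and $N$ is always large. An event has *overwhelming probability* if it fails with probability $O(N^{-D})$ for every $D$. All orthonormal bases are chosen measurably.

## 2 A resolvent approach

The argument of this section follows the usual proof of the weak local semicircle law, as in [13]. What we need is that it remains uniform as the gap between the lobes closes.

Fix $0<\delta\le1/5$ and $K_0\ge1$, and assume

$$|C_{i\alpha}|\le N^{-\delta}. \tag{2.1}$$

Let $d=r-1=ab$ and

$$\mathcal D=\{z=E+\mathrm i\eta:\ 0\le E\le K_0,\ N^{-1+\delta}\le\eta\le1,\ |z|\ge d/K_0\}.$$

We put $G=(H-z)^{-1}$ and $u=N^{-1}\sum_\alpha G_{\alpha\alpha}$. Counting the zero eigenvalues gives

$$N^{-1}\sum_iG_{ii}=u-d/z. \tag{2.2}$$

Define $\zeta$, $m$ and $\tilde m$ by

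$$\zeta=z-\frac dz,\qquad m^2+\zeta m+1=0,\quad \operatorname{Im}m>0,\qquad \tilde m=-\frac1{z+m}=\frac{m-d/z}{r}. \tag{2.3}$$

On $\mathcal D$ we have $|\zeta|\le K$ and $\operatorname{Im}\zeta\ge\eta$, and both $|m|$ and $|\tilde m|$ lie between $c$ and $K$. Let $p,q$ run over all indices of $H$, and set $m_\alpha=m$, $m_i=\tilde m$. We claim that, with overwhelming probability,

$$\Lambda(z):=\max_{p,q}|G_{pq}-\delta_{pq}m_p|\le N^{-\delta/7}\qquad\text{for all }z\in\mathcal D. \tag{2.4}$$

We use the large deviation bounds of [13, Lemma 3.8]. Let $h_p$ be $O(N)$ independent centered variables with $\mathbb E|h_p|^2=1/N$ and $|h_p|\le N^{-\delta}$. For a deterministic vector $A$ and matrix $B$, with overwhelming probability,

$$\begin{aligned}\Big|\sum A_ph_p\Big|&\le N^{\delta/10}\big(N^{-\delta}\max|A_p|+N^{-1/2}|A|\big),\\ \Big|\sum\bar h_pB_{pq}h_q-N^{-1}\operatorname{Tr}B\Big|&\le N^{\delta/10}\big(N^{-\delta}\max|B_{pq}|+N^{-1}\|B\|_{HS}\big).\end{aligned} \tag{2.5}$$

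Let $G^{(p)}$ be the resolvent with row and column $p$ removed. For $q,q'\neq p$ the Schur formulas are

$$\frac1{G_{pp}}=-z-\sum_{q,q'}H_{pq}G^{(p)}_{qq'}H_{q'p},\qquad G_{pq}=-G_{pp}\sum_{q'}H_{pq'}G^{(p)}_{q'q},\qquad G^{(p)}_{qq'}=G_{qq'}-\frac{G_{qp}G_{pq'}}{G_{pp}}. \tag{2.6}$$

The Ward identity $\sum_q|G_{pq}|^2=\sum_q|G_{qp}|^2=\operatorname{Im}G_{pp}/\eta$ and the last formula give $\sum_{q\ne p}|G_{qq}-G^{(p)}_{qq}|\le1/\eta$.

Take an $N^{-4}$-net of $\mathcal D$, and join each of its points to the line $\eta=1$ by a vertical grid of mesh at most $N^{-4}$. These grids lie in $\mathcal D$. The functions $G,m,\tilde m$ are analytic and bounded by $1/\eta$, hence $O(N^2)$-Lipschitz, so it suffices to treat grid points. We work on the event, of overwhelming probability, that (2.5) holds for all the sums in (2.6) at all grid points.

Call a grid point *controlled* if $\eta=1$ or $\Lambda\le\frac12\min(|m|,|\tilde m|)$. At such a point all entries of $G$ and of the $G^{(p)}$ are bounded. With $\psi=N^{-\delta/3}$, equations (2.2), (2.5), (2.6) and the Ward identity give

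$$G_{\alpha\alpha}^{-1}=-\zeta-u+O(\psi),\qquad G_{ii}^{-1}=-z-u+O(\psi),\qquad G_{pq}=O(\psi)\quad(p\ne q).$$

We compare these with (2.3), and also multiply the first by $G_{\alpha\alpha}$ and average. This yields

$$\Lambda\le K(|u-m|+\psi),\qquad |u-m|\,|u-m^{-1}|=|u^2+\zeta u+1|\le\rho^2, \tag{2.7}$$

where $\rho=K\sqrt\psi$.

It remains to select the correct root. The separation $\kappa=|m-m^{-1}|$ satisfies

$$\kappa^2=|\zeta^2-4|=\frac{|z^2-a^2|\,|z^2-b^2|}{|z|^2}\asymp|z-a|\,\frac{|z-b|}{|z-b|+b}, \tag{2.8}$$

because $|z+a|\asymp1$ and $|z+b|\asymp|z|\asymp|z-b|+b$ on $\mathcal D$. The last expression increases with $\eta$. Thus, going down a vertical line, $\kappa$ can grow by at most a constant factor, uniformly in $r$.

At $\eta=1$ we have $|u-m^{-1}|\ge\operatorname{Im}\zeta\ge1$, so $|u-m|\le\rho$. We now descend the grid, assuming inductively that the current point is controlled. As long as $\kappa>4\rho$, continuity from the preceding point gives $|u-m|\le2\rho$. Then $|u-m^{-1}|\ge2\rho$, and (2.7) restores $|u-m|\le\rho$. Once $\kappa\le4\rho$, we have $\kappa\le K\rho$ at all later points, and (2.7) gives $|u-m|\le\rho+\kappa\le K\rho$. In both cases $\Lambda\le KN^{-\delta/6}$, so the next point is controlled. This proves (2.4).

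## 3 Replacing the matrix elements one at a time

In this section we fix $0<\tau<1$ and prove (1.3) under the assumptions

$$\nu\ge N^\tau,\qquad \mathbb E|X_{i\alpha}|^4\le K. \tag{3.1}$$

Set $\delta=\tau/20$, $\ell=N^{-1+2\delta}$ and $\Theta=N^{-\delta/7}$. By (1.2), $\ell=o(w/\sqrt N)$. We call a block *admissible* if it also satisfies (2.1).

The method is a Green function comparison [14]. We arrange it so that the weak bound (2.4) suffices and no rigidity estimate is needed.

### 3.1 A smooth counting function

Let $\phi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For levels $t_1,\dots,t_k$ within $O(w/\sqrt N)$ of $b$, define

$$\mathcal N_t(C)=\sum_j\phi\Big(\frac{\lambda_j-t}{\ell}\Big),\qquad F(C)=\prod_{j=1}^k\phi\big(j-\mathcal N_{t_j}(C)\big).$$

Then

$$\mathbf 1\{\lambda_j\le t_j,\ j\le k\}\le F\le\mathbf 1\{\lambda_j\le t_j+\ell,\ j\le k\}. \tag{3.2}$$

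Let $\mathcal U(C)$ be the set of matrices obtained from $C$ by replacing at most two entries by numbers of modulus at most $N^{-\delta}$. Let $\partial^n$ be any partial derivative of order $n$ in the real coordinates of the entries. We claim that for admissible blocks

$$\mathbb E\sup_{C'\in\mathcal U(C)}|\partial^nF(C')|\le K\Theta,\qquad1\le n\le6. \tag{3.3}$$

Let $t$ be one of the levels, and consider $z$ with $E\in[t,t+\ell]$ and $N^{-1+\delta}\le\eta\le\ell$. Since $b\asymp\nu/N$, we have $|z-b|\le Kb\nu^{-2/3}$, and $z\in\mathcal D$ for a suitable $K_0$. Moreover,

$$\zeta+2=(z-b)(1+a/z)=O(\nu^{-2/3}),\qquad(m-1)^2=-(\zeta+2)m.$$

Hence (2.4) gives, entrywise and with overwhelming probability,

$$G(z)=G_0+O(\Theta). \tag{3.4}$$

Here $G_0$ is the constant diagonal matrix with entries $1$ at the indices $\alpha$ and $-1/(1+b)$ at the indices $i$. Because $G_0$ is *real*, (3.4) also holds at $\bar z$. This is the only place where we use that $t$ is near an edge.

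The estimate extends to the resolvent $G'$ of every $C'\in\mathcal U(C)$. Indeed, $G'=G-G(H'-H)G'$, and $H'-H$ has at most four nonzero entries, each $O(N^{-\delta})$. This first bounds the entries of $G'$, and then gives $G'-G=O(N^{-\delta})$ entrywise.

Put $g(x)=\phi((x-t)/\ell)$ and $f=g'$. Since $t>0$, we have $\operatorname{Tr}g(H)=\mathcal N_t+M$. Its derivative in a Hermitian direction $\Delta$ is $\operatorname{Tr}\Delta f(H)$. Let $\chi$ be a smooth function supported in $[-1,1]$ and equal to $1$ near $0$, and let $J$ be a large integer. The Helffer–Sjöstrand formula reads

$$f(H)=\frac1\pi\int\bar\partial\tilde f(z)\,G(z)\,d^2z,\qquad\tilde f(E+\mathrm i\eta)=\chi(\eta/\ell)\sum_{j=0}^Jf^{(j)}(E)\frac{(\mathrm i\eta)^j}{j!}.$$

The function $\tilde f$ is supported in $[t,t+\ell]\times[-\ell,\ell]$, and

$$|\bar\partial\tilde f|\le K\ell^{-2}(|\eta|/\ell)^J,\qquad\int\bar\partial\tilde f\,d^2z=0.$$

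Differentiating further with $\partial G=-G\Delta G$, we find

$$\partial^n\mathcal N_t=\frac1\pi\int\bar\partial\tilde f(z)\,\big[P(G(z))-P(G_0)\big]\,d^2z, \tag{3.5}$$

where $P$ is a polynomial of degree $n$ in the matrix entries, with boundedly many terms and bounded coefficients. The constant $P(G_0)$ could be subtracted because $\bar\partial\tilde f$ has integral zero.

On the event (3.4), the region $|\eta|\ge N^{-1+\delta}$ contributes $O(\Theta)$. On the remaining region we use $\|G\|\le1/|\eta|$ and obtain $O(\ell^{-n}N^{-\delta(J-n)})$, which is $O(1/N)$ for large $J$. The same norm bound shows that (3.5) is always $O(N^n)$, so the exceptional event is negligible. The chain rule now gives (3.3).

### 3.2 The third moment

Let $C$ and $\hat C$ be independent admissible blocks of the same size and the same $\beta$. We pass from one to the other by replacing entries in turn. Every intermediate block is admissible.

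Consider the step at position $(i,\alpha)$, and let $Y$ be the intermediate block with that entry set to zero. Expand $F$ about $Y$ to third order in this entry. The terms of order at most two have equal expectations for the two laws. By (3.3), the remainders have expectation $O(N^{-2}\Theta)$. What is left is a bounded number of terms

$$O(N^{-3/2})\,\mathbb E\Phi(Y),$$

where $\Phi$ is a third derivative of $F$ in the entry $(i,\alpha)$.

There are $MN$ steps, so we must gain a further factor $N^{-1/2}$. Such gains are usually obtained from a parity count in a resolvent expansion [15]. Here a symmetry gives the gain directly.

Let $Y^\flat$ be $Y$ with the sign of column $\alpha$ reversed. This operation preserves singular values, hence $F$, and therefore changes the sign of $\Phi$. Thus

$$2\,\mathbb E\Phi(Y)=\mathbb E\Phi(Y)-\mathbb E\Phi(Y^\flat).$$

The laws of $Y$ and $Y^\flat$ differ in at most $M-1$ entries, and the first two moments of those entries agree. We replace them one at a time, now expanding $\Phi$ to second order. Each remainder involves a sixth derivative of $F$, evaluated at an admissible block with two entries altered. By (3.3) its expectation is $O(N^{-3/2}\Theta)$. Hence $\mathbb E\Phi(Y)=O(N^{-1/2}\Theta)$, and summing over the original $MN$ steps gives

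$$|\mathbb EF(C)-\mathbb EF(\hat C)|\le K\Theta. \tag{3.6}$$

Since $\ell=o(w/\sqrt N)$, equations (3.2) and (3.6) show that if one admissible sequence of given dimensions satisfies (1.3), then all do.

### 3.3 Large matrix elements

Now assume only (3.1). Put $T=\frac12N^{1/2-\delta}$. Let $\bar X$ have independent entries, distributed as $X_{i\alpha}$ conditioned on $|X_{i\alpha}|\le T$. Viewed as a vector in $\mathbb R^\beta$, such an entry has mean $O(T^{-3})$ and covariance $\Sigma_{i\alpha}=\beta^{-1}I+O(T^{-2})$. The entries

$$\hat X_{i\alpha}=(\beta\Sigma_{i\alpha})^{-1/2}(\bar X_{i\alpha}-\mathbb E\bar X_{i\alpha}) \tag{3.7}$$

form an admissible block.

The matrix $\mathbb E\bar X$ has norm $O(NT^{-3})$. The matrix $\bar X-\mathbb E\bar X-\hat X$ has independent centered entries of $L^4$ norm $O(T^{-2})$. By Latała's theorem [16], a block with independent centered entries of $L^4$ norm at most $1$ has expected norm $O(\sqrt N)$. Therefore

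$$\mathbb E\|\bar X-\hat X\|\le KN^{-1/2+3\delta}=o(w). \tag{3.8}$$

In the Gaussian case we may couple $X=\bar X$ with overwhelming probability. Then (3.8) shows that $\hat X$ satisfies (1.3). By Section 3.2 every admissible sequence does so, and by (3.8) so does every $\bar X$.

To return to $X$ we use the deletion of rows and columns from [9]. We may construct $X$ from $\bar X$ by choosing a random set of positions, independent of $\bar X$, and overwriting them with values conditioned to exceed $T$ in modulus. The expected number of positions is $O(N^2T^{-4})=O(N^{4\delta})$. With probability tending to one there are at most $n=\lceil N^{5\delta}\rceil$ of them.

Condition on these positions, and choose $n$ rows and $n$ columns, each family covering all of them. Let $X^{\rm row}$ and $X^{\rm col}$ be obtained from $X$ by deleting the chosen rows and the chosen columns, respectively. The min-max principle gives

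$$\sigma_j(X^{\rm row})\le\sigma_j(X)\le\sigma_j(X^{\rm col}). \tag{3.9}$$

Both outer matrices are fixed submatrices of $\bar X$. The preceding argument applies to them, since replacing $\nu$ by $\nu-n\sim\nu$ affects only constants. Their centerings differ from $\sqrt M-\sqrt N$ by $O(n/\sqrt N)=o(w)$, and their scales are $(1+o(1))w$. The joint distribution function for $X$ is thus squeezed between two with the same limit. This proves (1.3) under (3.1).

## 4 Tao and Vu's method extended to blocks with finite variance

When $\nu$ is small, (3.4) is no longer available. Instead we keep $s$ columns and project them orthogonally to all the others. This produces an $(s+\nu)\times s$ block that is nearly Gaussian and has nearly the same rescaled small singular values. The scheme, including inequality (4.7) below, is due to Tao and Vu [10]. The new ingredients are the estimates (4.5) and (4.6), which need no higher moments.

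We assume $\nu\le\sqrt N$ and

$$\mathbb E|X_{i\alpha}|^2\mathbf 1\{|X_{i\alpha}|>T\}\le\omega(T),\qquad T\ge1, \tag{4.1}$$

where $\omega$ decreases to zero. We may suppose $\omega(T)\ge1/T$. Constants may depend on $\omega$. Set

$$\theta=\omega(N^{1/4})^{1/4},\qquad\vartheta=\omega(\theta^{-1/4})^{1/4}.$$

Both tend to zero, with $\theta\ge N^{-1/16}$ and $\theta^{1/4}\le\vartheta^4$. We write $\pi$ for the Prokhorov distance between laws, using the Hilbert–Schmidt norm on matrices and the maximum norm on $\mathbb R^k$.

### 4.1 Projections of a single vector

We first record two estimates of a standard kind. Let $Y$ have independent standard entries satisfying (4.1). For a deterministic orthogonal projection $P$ of rank $n$, a unit vector $e$, and $T\ge1$,

$$\mathbb P(|PY|<\sqrt n/4)\le Ke^{-cn}, \tag{4.2}$$

$$\mathbb E|\langle e,Y\rangle|^2\mathbf 1\{|\langle e,Y\rangle|>T\}\le K\omega(\sqrt T). \tag{4.3}$$

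For (4.2), let $Y'$ be an independent copy of $Y$. Then $y=Y-Y'$ has the same law as $(\varepsilon_iy_i)$, with independent random signs $\varepsilon_i$. By (4.1) there is a constant $T_0$ such that $\mathbb E|y_i|^2\mathbf 1\{|y_i|\le T_0\}\ge1$. Since $\sum P_{ii}^2\le\sum P_{ii}=n$, Hoeffding's inequality gives

$$\sum_iP_{ii}|y_i|^2\mathbf 1\{|y_i|\le T_0\}\ge n/2$$

outside an event of probability $e^{-cn}$. Fix such a $y$, and fix the signs at which $|y_i|>T_0$. As a function of the other signs, $|P(\varepsilon_iy_i)|$ is convex and $T_0$-Lipschitz, with mean square at least $n/2$. By Talagrand's inequality [17] it has subgaussian tails on the scale $T_0$ about its median, and hence about its root mean square. It is therefore at least $\sqrt n/2$ outside probability $Ke^{-cn}$. Finally, $\mathbb P(|PY|<\sqrt n/4)^2\le\mathbb P(|Py|<\sqrt n/2)$.

For (4.3), split each entry at modulus $\sqrt T$ and center both parts. This gives $\langle e,Y\rangle=Z_1+Z_2$ with $\mathbb E|Z_1|^4\le KT$ and $\mathbb E|Z_2|^2\le\omega(\sqrt T)$. The integrand in (4.3) is at most $16|Z_1|^4/T^2+4|Z_2|^2$, and (4.3) follows.

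### 4.2 The projected block

Let $S$ be a fixed set of $s\le\sqrt N$ columns, and $X_S$ the corresponding submatrix. Let $V$ be an $M\times n$ matrix with orthonormal columns, where $n\le2s$. Suppose that $V$ depends only on the columns of $X$ outside $S$, and that its range is orthogonal to them. We claim that

$$\pi(V^*X_S,\Gamma_{n,s})\le Ks^2\vartheta. \tag{4.4}$$

Let $v_i$ be the $i$-th column of $V^*$. The main step is to show that, outside probability $K\theta^{1/2}$,

$$\max_i|v_i|^2\le K\theta. \tag{4.5}$$

Truncate the entries of $X$ at modulus $N^{1/4}$ and standardize them as in (3.7). The resulting block $\hat X$ satisfies (2.1) with $\delta=1/5$, and $\mathbb E\|X-\hat X\|_{HS}^2\le KN^2\theta^4$. At $z=\mathrm i\theta$ and $z=\mathrm i\theta/4$ we have $\zeta\to0$. So (2.4), applied to $\hat X$, gives $\operatorname{Im}u=1+o(1)$ at both points with overwhelming probability.

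Let $\hat n$ be the number of singular values of $\hat X$ not exceeding $\theta\sqrt N$. From $\operatorname{Im}u(\mathrm i\eta)=N^{-1}\sum_j\eta/(\lambda_j^2+\eta^2)$ we get

$$\operatorname{Im}u(\mathrm i\theta/4)\le\frac{4\hat n}{N\theta}+\frac12\operatorname{Im}u(\mathrm i\theta),$$

and so $\hat n\ge\theta N/9$. By Markov's inequality, outside probability $K\theta^{1/2}$ the matrix $X-\hat X$ has at most $\theta^{3/2}N$ singular values above $\theta\sqrt N$. Intersecting subspaces, we find a space of vectors $\xi$ vanishing on $S$, of dimension at least

$$\hat n-\theta^{3/2}N-s\ge n_0:=\lceil\theta N/10\rceil,$$

on which $|X\xi|\le2\theta\sqrt N|\xi|$.

Delete the columns in $S$. Let $x_i$ be the $i$-th row of what remains, and $Y_i$ the matrix of the other rows. Let $\Pi_i$ project onto the $n_0$ lowest eigenvectors of $Y_i^*Y_i$. We have just shown that $\|Y_i\Pi_i\|\le2\theta\sqrt N$ for all $i$. Since $\Pi_i$ is independent of $x_i$, (4.2) gives $|x_i\Pi_i|^2\ge c\theta N$ for all $i$, with overwhelming probability.

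A unit vector $y$ in the range of $V$ satisfies $\bar y_ix_i=-y'^*Y_i$, where $y'$ is $y$ without its $i$-th coordinate. Multiplying by $\Pi_i$ gives $|y_i|^2\le K\theta$. Taking the supremum over $y$ proves (4.5).

Now condition on the columns outside $S$, and assume (4.5). The matrix $V^*X_S=\sum_{i,\,\alpha\in S}X_{i\alpha}v_ie_\alpha^T$ lies in a real space of dimension $D\le4s^2$. For Gaussian $X_S$ it has the law of $\Gamma_{n,s}$.

Given a Borel set $\mathcal A$ and $0<\rho\le1$, mollify the indicator of its $\rho/2$-neighborhood on the scale $\rho/(2\sqrt D)$ in each coordinate. The resulting function lies between the indicators of $\mathcal A$ and of its $\rho$-neighborhood. Its second and third derivatives in unit directions are at most $K(D/\rho)^3$. Replacing one entry $X_{i\alpha}$ by a Gaussian changes its expectation by at most

$$K(D/\rho)^3|v_i|^2\big(|v_i|\theta^{-1/4}+\omega(\theta^{-1/4})\big)\le K(D/\rho)^3|v_i|^2\vartheta^4.$$

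Here we bounded the Taylor remainder by the third derivative when $|X_{i\alpha}|\le\theta^{-1/4}$, and by the second otherwise. Since $\sum_i|v_i|^2=n$, the total change is at most $Ks^8\rho^{-3}\vartheta^4$. Taking $\rho=s^2\vartheta$ proves (4.4), which is trivial if $s^2\vartheta>1$.

### 4.3 The rows of the inverse

Let $X_\alpha$ be column $\alpha$, and let $R_\alpha\in(0,\infty]$ be the reciprocal of its distance from the span of the other columns. Equivalently, $R_\alpha$ is the least constant such that $|\xi_\alpha|\le R_\alpha|X\xi|$ for all $\xi$.

Let $L$ be an integer with $L_0\le L\le\sqrt N$, where $L_0$ is a large constant. We construct an event $\Omega$ on which $X$ has rank $N$, such that for $T\ge1$

$$\mathbb P(\Omega^c)\le K(L^{-1}+L\vartheta),\qquad\mathbb E\Big[\frac{\mathbf 1_\Omega}N\sum_\alpha R_\alpha^2\mathbf 1\{R_\alpha>L^4T\}\Big]\le K\big(L^{10}\omega(\sqrt T)+L^{-2}\big). \tag{4.6}$$

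Suppose $\alpha\notin J$, and let $P$ be an orthogonal projection that annihilates all columns outside $J\cup\{\alpha\}$. Applying $P$ to $X\xi$ shows that

$$R_\alpha|PX_\alpha|\le1+\sum_{\gamma\in J}R_\gamma|PX_\gamma|, \tag{4.7}$$

provided $PX_\alpha\ne0$ and the $R_\gamma$ with $\gamma\in J$ are finite. We use this on a sequence of scales, so that each $\alpha$ is handled with as small a set $J$ as possible.

Put $L_n=2^nL$ and $J_n=\{1,\dots,L_n\}$ for $0\le n\le n_*$, where $n_*$ is the last index with $L_n\le\sqrt N$. For $\alpha\notin J_n$, choose $L_n$ orthonormal vectors $e_l$ that are orthogonal to the columns outside $J_n\cup\{\alpha\}$ and depend only on those columns. Let $P_{n,\alpha}$ project onto their span, and define

$$\mathcal E_{n,\alpha}=\{|P_{n,\alpha}X_\alpha|\ge1\},\qquad Z_{n,\alpha}=1\vee\max_{l,\ \gamma\in J_n}|\langle e_l,X_\gamma\rangle|,\qquad D_n=1\vee\max_{\gamma\in J_n}R_\gamma.$$

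By (4.2), the event $\mathcal E_{n,\alpha}$ fails with probability at most $Ke^{-cL_n}$, conditionally on all columns other than $\alpha$. The variable $Z_{n,\alpha}$ does not depend on column $\alpha$, and $\mathbb EZ_{n,\alpha}^2\le2L_n^2$. By (4.7),

$$R_\alpha\le L_n^2D_nZ_{n,\alpha}\qquad\text{on }\mathcal E_{n,\alpha}. \tag{4.8}$$

Let $\Omega$ be the event on which the following three conditions hold.

1. $D_0\le L^2$.
2. For $n<n_*$ and $\alpha\in J_{n+1}\setminus J_n$, the event $\mathcal E_{n,\alpha}$ occurs and $Z_{n,\alpha}\le L_n^2$.
3. For $\alpha\notin J_{n_*}$, the event $\mathcal E_{n_*,\alpha}$ occurs.

Apply (4.4) with $S=\{\gamma\}$ and $V$ a single unit vector. Since $1/R_\gamma\ge|V^*X_\gamma|$, we get $\mathbb P(R_\gamma>L^2)\le K(L^{-2}+\vartheta)$. So the first condition fails with probability at most $K(L^{-1}+L\vartheta)$. The other two fail with total probability at most

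$$K\sum_nL_n\big(e^{-cL_n}+L_n^{-2}\big)+KNe^{-c\sqrt N}\le K/L.$$

This is the first half of (4.6).

On $\Omega$, (4.8) gives $D_{n+1}\le L_n^4D_n$, and so $D_n\le L_n^{4n+2}$. For each $\alpha\notin J_0$ there is a least $n$ such that $\alpha\notin J_n$ and $\mathcal E_{n,\alpha}$ occurs. In particular every $R_\alpha$ is finite, and $X$ has rank $N$. Using (4.8) at this least $n$, we obtain

$$\mathbf 1_\Omega R_\alpha^2\mathbf 1\{R_\alpha>L^4T\}\le L^8Z_{0,\alpha}^2\mathbf 1\{Z_{0,\alpha}>T\}+\sum_{n\ge1:\ \alpha\notin J_n}L_n^{8n+8}Z_{n,\alpha}^2\mathbf 1_{\mathcal E_{n-1,\alpha}^c}.$$

For $\alpha\in J_0$ the left side vanishes. By (4.3), the first term on the right has expectation at most $KL^{10}\omega(\sqrt T)$. In the sum we integrate over column $\alpha$ first, and bound the expectation by $K\sum_nL_n^{8n+10}e^{-cL_n}$. Since $n\le\log_2L_n$, this is at most $KL^{-2}$. This completes the proof of (4.6).

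### 4.4 The decimation step

For a matrix $B$ with $n$ columns, let

$$\mu(B)=\big((1+n\sigma_j(B)^2)^{-1}\big)_{j\le k}.$$

We now show that, for $\max(k,\nu)\le s\le\sqrt N$,

$$\pi\big(\mu(X),\mu(\Gamma_{s+\nu,s})\big)\le K\big(\omega(s^{1/16})^{1/12}+s^{5/2}\vartheta\big). \tag{4.9}$$

Take $T=s^{1/8}$ and $L=\lfloor\omega(s^{1/16})^{-1/12}\rfloor\le s$. We may assume $L\ge L_0$, since otherwise (4.9) is trivial.

Choose $S$ uniformly among the sets of $s$ columns, independently of $X$. Take $V$ as in Section 4.2, with $s+\nu$ columns, and put $B=V^*X_S$. On $\Omega$ the range of $V$ is the whole orthogonal complement of the other columns. The Schur complement formula then gives

$$\big((X^*X)^{-1}\big)_{SS}=(B^*B)^{-1}. \tag{4.10}$$

Let $U_\alpha$ be the rows of $(X^*X)^{-1}X^*$. Their Gram matrix is $(X^*X)^{-1}$, and $|U_\alpha|=R_\alpha$. Consider

$$Q=\frac1N\sum_\alpha U_\alpha^*U_\alpha,\qquad Q_S=\frac1s\sum_{\alpha\in S}U_\alpha^*U_\alpha.$$

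The nonzero eigenvalues of $Q$ are $1/(N\sigma_j(X)^2)$. By (4.10), those of $Q_S$ are $1/(s\sigma_j(B)^2)$. Since $x\mapsto x/(1+x)$ is $1$-Lipschitz on $[0,\infty)$, Weyl's inequality gives

$$|\mu(X)-\mu(B)|_\infty\le\|Q-Q_S\|.$$

The matrix $Q_S$ is a sample mean, drawn without replacement, whose expectation over $S$ is $Q$. The terms with $R_\alpha\le L^4T$ contribute a Hilbert–Schmidt variance of at most $(L^4T)^4/s$. The other terms are bounded by the triangle inequality and (4.6). Hence

$$\mathbb E\,\mathbf 1_\Omega\|Q-Q_S\|\le L^8s^{-1/4}+K\big(L^{10}\omega(s^{1/16})+L^{-2}\big)\le KL^{-2},$$

where we used $s^{-1/4}\le\omega(s^{1/16})\le L^{-12}$. Markov's inequality yields $\pi(\mu(X),\mu(B))\le K(L^{-1}+L\vartheta)$.

Finally, $B\mapsto\mu(B)$ is $\sqrt s$-Lipschitz. Applying (4.4) for each $S$ gives $\pi(\mu(B),\mu(\Gamma_{s+\nu,s}))\le Ks^{5/2}\vartheta$. Adding the two bounds proves (4.9).

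## 5 The crossover

### 5.1 Fixed $\nu$

Uniform integrability provides a function $\omega$ as in (4.1). In (4.9) we first let $N\to\infty$ with $s$ fixed, so that $\vartheta\to0$, and then let $s\to\infty$. By the Gaussian case of (1.4), $\mu(X)$ converges in law to $((1+\mathfrak b_j)^{-1})_{j\le k}$. This proves Theorem B.

In particular, Edelman's law, as quoted in [10], extends to square blocks of independent copies of any standard variable:

$$\mathbb P(N\sigma_1^2>t)\longrightarrow\begin{cases}e^{-t/2-\sqrt t},&\beta=1,\\ e^{-t},&\beta=2.\end{cases}$$

### 5.2 Slowly growing $\nu$

Under the hypotheses of Theorem C we may take $\omega(T)=KT^{-\epsilon}$, so that $\vartheta\le KN^{-\epsilon^2/256}$. Put $s=\lfloor N^{\epsilon^2/1000}\rfloor$. Since $\nu\le N^{10^{-6}\epsilon^3}$, we have $\nu^2=o(s)$, and the right side of (4.9) is

$$O\big(N^{-\epsilon^3/192000}\big)=o(\nu^{-3}).$$

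Let $w_n$ be the scale (1.2) for an $(n+\nu)\times n$ block. For both $n=s$ and $n=N$,

$$\sqrt n\,(\sqrt{n+\nu}-\sqrt n)=\frac\nu2+o(1),\qquad\sqrt n\,w_n=(1+o(1))\Big(\frac\nu{16}\Big)^{1/3}. \tag{5.1}$$

Put $y_j=\sqrt s\,\sigma_j(\Gamma_{s+\nu,s})$. The Gaussian case of (1.3) gives

$$\big((16/\nu)^{1/3}(y_j-\nu/2)\big)_{j\le k}\Longrightarrow(\mathfrak a_j)_{j\le k}. \tag{5.2}$$

By Strassen's theorem we can couple $\mu(X)$ and $\mu(\Gamma_{s+\nu,s})$ so that they differ by $o(\nu^{-3})$ with probability tending to one. By (5.2), their coordinates are then of order $\nu^{-2}$ with probability tending to one. In that range the map $x\mapsto(x^{-1}-1)^{1/2}$ has derivative $O(\nu^3)$. Therefore $\sqrt N\sigma_j(X)-y_j\to0$ in probability. Together with (5.1) and (5.2), this proves Theorem C.

### 5.3 Arbitrary growth

Assume the hypotheses of Theorem A, and put $\tau=10^{-6}$. Every subsequence has a further subsequence along which either $\nu\le N^\tau$ or $\nu\ge N^\tau$. In the first case Theorem C applies with $\epsilon=1$. In the second case Section 3 applies. The limit is (1.3) in both, which proves Theorem A.

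## Appendix: The lowest Gaussian eigenvalue

The result of [4] is that, for Gaussian blocks with $\nu\to\infty$, the points

$$(MN)^{1/6}(\sqrt M-\sqrt N)^{-4/3}\big(\sigma_j^2-(\sqrt M-\sqrt N)^2\big)$$

converge to the process $\{\mathfrak a_j\}$. Since $w/(\sqrt M-\sqrt N)\asymp\nu^{-2/3}$, taking square roots gives the scaling in (1.3). Even if the convergence is understood only in the vague sense, the form (1.3) follows once we know that no point escapes to $-\infty$. We check this here.

First let $\beta=2$. Put $W=\Gamma_{M,N}^*\Gamma_{M,N}$, $I_p=\mathbb E\operatorname{Tr}W^p$ and $e_\pm=(\sqrt M\pm\sqrt N)^2$. For $1\le p<\nu$ we have the recursion of [18] and the reciprocity law of [19]:

$$(p+2)I_{p+1}=(2p+1)(M+N)I_p-(p-1)(\nu^2-p^2)I_{p-1},\qquad I_{-p-1}=I_p\prod_{|j|\le p}(\nu+j)^{-1}.$$

Let $\delta_p\ge0$ be the least number such that $I_{p+1}/I_p\le e_+(1+\delta_p)\frac{p+1/2}{p+2}$. Then $\delta_0\le3$. Using $e_++e_-=2(M+N)$ and $e_+e_-=\nu^2$, the recursion gives

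$$\delta_p\le\frac{e_-}{e_+}\big(\delta_{p-1}+p^{-2}\big)+\frac{p^2}{e_+^2}.$$

Let $n=\lfloor\nu^{2/3}\rfloor$. Since $e_-/e_+\le1-c$, we get $\sum_{p\le n}\delta_p\le K$, and hence $I_n\le KNn^{-3/2}e_+^n$. Also $\prod_{|j|\le n}(\nu+j)\ge c\nu^{2n+1}$. Therefore

$$\mathbb E\operatorname{Tr}(e_-W^{-1})^{n+1}\le Ke_-N\nu^{-1}n^{-3/2}\le K.$$

Markov's inequality gives $\mathbb P(\sigma_1^2\le e_-(1-y/n))\le Ke^{-y}$ for $y>0$, as required.

For $\beta=1$, superpose the squared singular values of independent real blocks $\Gamma_{M,N}$ and $\Gamma_{M+1,N+1}$. By [20], the even-numbered points have the law of the spectrum of $W$. By (4.10), the smallest singular value of the larger block is stochastically smaller than that of the other. Hence $\mathbb P_{\beta=1}(\sigma_1\le t)^2\le\mathbb P_{\beta=2}(\sigma_1\le t)$, and the real case follows.
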